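# Linearity of formal CR mappings between nonsingular real algebraic hypersurfaces

Claude

*Autonomous unpublished manuscript*

## §1. Introduction and statement of the results

**1.1. Main theorem.** Let $V$ be a finite-dimensional complex vector space, $Y\subset\mathbb P(V)$ a connected projective manifold, and $\rho$ a Hermitian form on $V$ that does not vanish identically on $Y$. These data define a real algebraic set and its complexification:
$$M=\{[v]\in Y:\rho(v,v)=0\},\qquad \mathcal M=\{([v],[v'])\in Y\times\overline Y:\rho(v,v')=0\}.$$
We call $M$ *nonsingular* if it is nonempty and $d\rho\ne0$ everywhere on $\mathcal M$. It is then a compact real hypersurface of $Y$. We call $M$ *full* if $\rho$ is nondegenerate and $Y$ spans $\mathbb P(V)$.

**Theorem 1.2.** *Let $M\subset Y\subset\mathbb P(V)$ and $M'\subset Y'\subset\mathbb P(V')$ be nonsingular, with $M$ full, and suppose that*
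$$n=\dim Y\ge2,\qquad N=\dim Y'\le 2n-2.$$
*Let $h:(M,p)\to(M',p')$ be a formal CR mapping that does not send all of $(Y,p)$ into $M'$. Then there is a linear map $T:V\to V'$ with $T^*\rho'=\pm\rho$ and with the following properties.*

1. *If $N=n$ and $M'$ is full, then $T$ is an isomorphism carrying $Y$ onto $Y'$ and $M$ onto $M'$, and $h$ is the restriction of $T$.*
2. *If $\rho'$ has signature $(\dim V'-1,1)$, then $T$ carries $Y$ into $Y'$, and $h$ is the restriction of $T$.*
3. *In all cases $h=[u\,Tv+\psi]$. Here $v$ is a local lift of $Y$ to $V$, $u\neq0$ is a formal function, and $\psi$ is a formal map into an isotropic subspace orthogonal to $T(V)$.*

Nothing is assumed about the dimensions of $V$ and $V'$, or about the Levi forms at $p$ and $p'$. If $Y$ spans $\mathbb P(V)$, Bertini's theorem shows that $M$, when nonempty, is nonsingular and full for all $\rho$ outside a proper real algebraic subset. By (1), a member of this class is determined by its formal germ at any one point, together with the manifold $Y$ and its projective embedding.

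Veronese embeddings give the hypersurfaces of $\mathbb P^n$ defined by Hermitian polynomials of bidegree $(d,d)$. Thus two such hypersurfaces, with smooth complexifications and invertible coefficient matrices, are formally equivalent at some pair of points if and only if they are projectively equivalent. This solves the local equivalence problem for generic real algebraic hypersurfaces of every degree.

**1.3. Brief history.** Poincaré [17] and Alexander [1] showed that local equivalences of spheres are projective. Webster [20] proved that local equivalences of Levi-nondegenerate algebraic hypersurfaces are algebraic. He also obtained birationality under hypotheses on the Segre varieties, and he classified the ellipsoids. For later algebraicity theorems see [22].

Merker [14] and Mir [16] proved that formal equivalences of minimal, holomorphically nondegenerate real analytic hypersurfaces converge. General formal maps are treated by Meylan–Mir–Zaitsev [15] and Lamel–Mir [13]. These theorems give the regularity of a map. Our purpose is to determine the map itself.

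In positive codimension, linearity is due to Webster [21], Faran [9] and Huang [12] for spheres. The form (3) was found for hyperquadrics by Baouendi–Huang [5] and Baouendi–Ebenfelt–Huang [3]. The linearity theorems known to us concern hyperquadrics and a few other explicit models. Theorem 1.2 reaches Faran's range for nonsingular hypersurfaces of any degree in any projective manifold.

Ebenfelt–Huang–Zaitsev [8] asked whether the local CR structure of the intersection of a variety with a sphere determines the variety. They proved this in small codimension, and observed that it fails in general. Part (1) gives a positive answer in every codimension within the class of nonsingular intersections.

**1.4. Sharpness.** The bound on $N$ cannot be improved for any $Y'$.

**Proposition 1.5.** *Every connected projective manifold $Y'\subset\mathbb P(V')$ of dimension $2n-1$ contains a nonsingular $M'$ that receives a local holomorphic map from $S^{2n-1}$ for which conclusion (3) fails, although the map does not send an open set of $\mathbb C^n$ into $M'$.*

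**1.6. Real analytic sources.** Theorem 1.2 comes from a statement in which the source need be neither algebraic nor minimal, and the target may be singular.

Let $(M,0)\subset\mathbb C^n$ be a real analytic hypersurface. Let $K$ and $\overline K$ be the fraction fields of $\mathbb C[[t]]$ and $\mathbb C[[\tau]]$, where $\tau$ stands for $\bar t$. Let
$$\mathcal I\subset K\otimes_{\mathbb C}\overline K$$
be the ideal of all finite sums $\sum a_j(t)b_j(\tau)$ that vanish on $M$.

Let $M'\subset Y'\subset\mathbb P(V')$ be any set as in 1.1, with $N=\dim Y'$. Lift a formal map $h:(\mathbb C^n,0)\to Y'$ to a series $H\in V'[[t]]$ having one coordinate equal to $1$, and put
$$\rho'_h=\sum\rho'_{jk}H_j(t)\overline H_k(\tau).$$
Then $h$ is a formal CR mapping into $M'$ when $\rho'_h\in\mathcal I$, and it sends $(\mathbb C^n,0)$ into $M'$ when $\rho'_h=0$.

Let $m(h)$ be the transcendence degree of the field $\mathbb C(H)$. This is the dimension of the Zariski closure of $h$, and it is at least the generic rank of $h$. Let $\delta$ be the least integer $\ge0$ with $\dim\operatorname{Sing}\mathcal M'<2\delta$, where $\dim\emptyset=-1$. For nonsingular $M'$ we have $\delta=0$.

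**Theorem 1.7.** *Let $(M,0)\subset\mathbb C^n$, $n\ge2$, be a real analytic hypersurface that is not Levi-flat. Let $h$ be a formal CR mapping of $(M,0)$ into $M'$ such that*
$$N+\delta\le 2m(h)-2.\tag{1.8}$$
*Then $\rho'_h$ is nonzero and generates the ideal $\mathcal I$.*

**Corollary 1.9.** *Under the same hypotheses:*

1. *If a second formal CR mapping $g$ of $(M,0)$, into $M''=\{\rho''=0\}$, also satisfies (1.8), then $\rho''_g=\pm u(t)\bar u(\tau)\,\rho'_h$ for some nonzero $u\in K$.*
2. *Every formal CR mapping of $(M,0)$ into a sphere of any dimension is a rational function of $h$.*

For two spheres, (1) is a uniqueness statement of the kind proved in [8] in codimension less than $(n-1)/2$. When $M\subset Y$ is nonsingular and $h$ is the identity, (2) says that all formal CR mappings of $M$ into spheres are rational on $Y$. This extends Forstnerič's rationality theorem [10], in its form for holomorphic germs.

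**1.10. Summary of the proof.** In §3 we show that on every subvariety of a smooth complexification, one of the two morphisms of 1-jets of Segre varieties is generically finite. This is an analogue of Zak's theorems on Gauss maps and tangencies [23]. In §4 we deduce that $\rho'_h$ remains prime after any finitely generated extension of $\mathbb C(H)$. In §5 the second Segre chain shows that, over such an extension, the relations imposed by $M$ have height at most one. Hence $\rho'_h$ generates them, and linear algebra completes the proof in §6.

Zariski closures of formal maps are used in [15], and Segre chains come from the work of Baouendi–Ebenfelt–Rothschild [4]. Our use of Kähler differentials is modelled on Ax [2].

**1.11. Closing remark.** We treat only hypersurfaces. Those whose complexification has a large singular locus, such as the ellipsoids of [20], fall outside our hypotheses.

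## §2. Preliminaries and notations

**2.1. Defining equations.** We use normal coordinates $t=(w,z)$ and $\tau=(\zeta,\xi)$ in $\mathbb C^{n-1}\times\mathbb C$, as in [4,14]. The complexified germ has the two equivalent equations
$$r=z-\xi-i\overline\Theta(w,\zeta,\xi)=0,\qquad \bar r=\xi-z+i\sum_{\beta\neq0}\zeta^\beta\Theta_\beta(t)=0,\tag{2.2}$$
where $\overline\Theta(0,\zeta,\xi)=\overline\Theta(w,0,\xi)=0$. Either $(t,\zeta)$ or $(w,\tau)$ may serve as coordinates on it. If $M$ is not Levi-flat, then $\overline\Theta\ne0$, and so $\overline\Theta_\zeta\ne0$.

Let $\mathcal O$ be the localization of $\mathbb C[[t,\tau]]$ at the prime $(r)$. Its residue field is
$$\mathcal K=\operatorname{Frac}\mathbb C[[t,\zeta]]=\operatorname{Frac}\mathbb C[[w,\tau]].$$
No nonzero series in $t$ alone or in $\tau$ alone is divisible by $r$. Therefore $\mathcal A=K\otimes\overline K$ is a subring of $\mathcal O$, stable under all partial derivatives. The ideal $\mathcal I=\mathcal A\cap r\mathcal O$ is prime.

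**2.3. Holomorphic nondegeneracy.** Recall that $M$ is holomorphically nondegenerate exactly when the family consisting of $z$ and the $\Theta_\beta(t)$ has generic rank $n$ [14, Lemma 3.3].

**Lemma 2.4.** *If $M$ is holomorphically nondegenerate and $0\neq\rho'_h\in\mathcal I$, then $m(h)\ge n$.*

*Proof.* Otherwise $H$ has generic rank less than $n$, so a nonzero formal vector field $Z=\sum a_j(t)\partial_{t_j}$ annihilates $H$. Write $\rho'_h=ar^k$ with $k\ge1$ and $r\nmid a$. From $Z\rho'_h=0$ we get $r\mid Zr$. Thus $Z\bar r$ vanishes on $\{r=0\}$. Since $Z\bar r$ depends only on $(t,\zeta)$, it is zero. So $Z$ annihilates $z$ and all the $\Theta_\beta$, a contradiction. $\square$

## §3. Jets of Segre varieties

**3.1. The two jet maps.** In §§3 and 4, $Y_1$ and $Y_2$ are connected projective manifolds of dimension $N\geq1$, with ample line bundles $L_1$ and $L_2$. We let $X\subset Y_1\times Y_2$ be the divisor of a nonzero section $\rho$ of $L_1\boxtimes L_2$.

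Along $X$, the partial differential $\partial_i\rho$ is a well-defined section of $T^*Y_i\otimes L_1\otimes L_2$. Let $C_i\subset X$ be its zero set, so that $\operatorname{Sing}X=C_1\cap C_2$. Define
$$\varphi_i:X\setminus C_i\to\mathbb P(T^*Y_i),\qquad(y_1,y_2)\mapsto(y_i,[\partial_i\rho]).$$
Thus $\varphi_1(y_1,y_2)$ is the 1-jet at $y_1$ of the Segre variety $\{\rho(\cdot,y_2)=0\}$.

**Theorem 3.2.** *Suppose that $C_1\cap C_2=\emptyset$. For every irreducible closed subvariety $\Sigma\subset X$, there is an index $i$ such that $\Sigma\not\subset C_i$ and $\varphi_i|_\Sigma$ is generically finite onto its image.*

*Proof.* Let $B$ be the projection of $\Sigma$ to $Y_2$. A subscript $b$ denotes the fibre over $b\in B$.

Suppose first that $\Sigma\cap C_2$ does not project onto $B$. For general $b$, the restriction of $\varphi_2$ to the compact fibre $\Sigma_b$ is given by sections of $L_1$ without common zeros. It is finite because $L_1$ is ample. As $\varphi_2$ also records $b$, we may take $i=2$.

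Suppose now that an irreducible component $W$ of $\Sigma\cap C_2$ projects onto $B$. Then $W\cap C_1=\emptyset$, so $\Sigma\not\subset C_1$. Assume that $\varphi_1|_\Sigma$ is not generically finite. All components of its fibres then have positive dimension.

Put $e=\dim\Sigma-\dim W$. Choose a general point $c\in W$, lying over $b$. A system of parameters of the local ring $\mathcal O_{\Sigma,W}$ shows that, in a Zariski neighbourhood $U\subset\Sigma\setminus C_1$ of $c$, the set $W$ is the zero set of $e$ regular functions. Moreover,
$$\dim_cW_b=\dim W-\dim B,\qquad\dim_c\Sigma_b\ge\dim\Sigma-\dim B.$$
Cut $\Sigma_b$ by $\dim_cW_b$ general hypersurfaces through $c$, take a component through $c$, and shrink it. We obtain an irreducible locally closed set $G\subset\Sigma_b\cap U$ with
$$\dim G\ge e,\qquad G\cap W=\{c\}.$$

Consider
$$S=\{(x,y)\in G\times U:\varphi_1(x)=\varphi_1(y)\}.$$
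It contains the diagonal of $G$. This diagonal is not a component of $S$, because the fibre of $\varphi_1$ through each $x\in G$ has positive dimension at $x$. Hence $\dim_{(c,c)}S\ge e+1$. Imposing the $e$ equations $y\in W$, we find an irreducible curve in $S\cap(G\times W)$ through $(c,c)$.

On the smooth projective model of this curve, $x$ and $y$ extend to morphisms of the form
$$x=(\alpha,b),\qquad y=(\alpha,\beta),$$
and $y$ takes its values in $W$. Since $W$ misses $C_1$, the section $\partial_1\rho\circ y$ vanishes nowhere. It therefore embeds $\alpha^*L_1^{-1}\otimes\beta^*L_2^{-1}$ as a subbundle of $\alpha^*T^*Y_1$.

The section $\partial_1\rho\circ x$ is a nonzero morphism $\alpha^*L_1^{-1}\to\alpha^*T^*Y_1$. By the definition of $S$, it takes values in this subbundle generically, hence everywhere. Thus $\beta^*L_2^{-1}$ has a nonzero section. Since $L_2$ is ample, $\beta$ is constant, and so equal to $b$. Then $x=y$, and the curve lies in $(G\cap W)^2=\{(c,c)\}$. This is absurd. $\square$

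**3.3. Horizontal subvarieties.** Call an irreducible closed subvariety $\Sigma\subset X$ *horizontal* if the 1-form $\partial_1\rho$ vanishes on its general tangent space. The same then holds for $\partial_2\rho$, since $d\rho$ vanishes there. A product $\Sigma_1\times\Sigma_2$ contained in $X$ is horizontal.

**Theorem 3.4.** *Let $\delta\ge0$ be an integer with $\dim\operatorname{Sing}X<2\delta$. Every horizontal subvariety has dimension at most $N+\delta-1$.*

*Proof.* Let $\delta=0$, and choose $i$ as in Theorem 3.2. Let $A$ be the projection of $\Sigma$ to $Y_i$. At a general point, $T\Sigma$ maps onto $TA$, so $\partial_i\rho$ annihilates $TA$. Hence $\varphi_i$ maps $\Sigma$ generically finitely into the projectivized conormal variety of $A$. That variety has dimension $N-1$.

Let $\delta\ge1$, argue by induction, and suppose that $k=\dim\Sigma\ge N+\delta$. Since $k\le2N-1$, we have $N\ge2$. Take general hyperplane sections $Y_i^0\subset Y_i$. They are smooth and connected. By Bertini's theorem, the divisor $X^0=X\cap(Y_1^0\times Y_2^0)$ is smooth outside $\operatorname{Sing}X$. So $\dim\operatorname{Sing}X^0<2(\delta-1)$.

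As $k>N$, the projection of $\Sigma$ to $Y_1$ has positive dimension, and $\Sigma$ meets $Y_1^0\times Y_2$. The intersection has dimension $k-1>N-1$, so for the same reason it meets $Y_1^0\times Y_2^0$. A component of the resulting set has dimension $k-2$ and is not contained in $\operatorname{Sing}\Sigma$. It is therefore horizontal in $X^0$. Induction gives $k-2\le(N-1)+(\delta-1)-1$, a contradiction. $\square$

## §4. Irreducibility of the complexification

**4.1. Pulling back by products.** We keep the notation of 3.1 and the integer $\delta$ of Theorem 3.4.

**Theorem 4.2.** *Let $f_i:\Gamma_i\to Y_i$ be finite morphisms, not necessarily surjective, from normal irreducible projective varieties. Suppose that*
$$\dim\Gamma_1+\dim\Gamma_2\ge N+\delta+2.$$
*Then $(f_1\times f_2)^*\rho$ is nonzero, and its divisor is reduced and irreducible.*

*Proof.* Write $\Gamma=\Gamma_1\times\Gamma_2$, $f=f_1\times f_2$ and $m=\dim\Gamma$. If $f^*\rho=0$, then $f(\Gamma)$ is a product of dimension $m$ contained in $X$. This contradicts Theorem 3.4.

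Suppose that the ample divisor $D=\operatorname{div}f^*\rho$ is reducible or has a multiple component. We claim that there is an irreducible subvariety $\Sigma$ of dimension $m-2$ lying either in two components of $D$ or in a multiple component.

This is clear if there is a multiple component. Otherwise, cut $\Gamma$ by $m-2$ general very ample divisors. The result is a normal irreducible surface that meets every component of $D$. Its intersection with $D$ is connected, because ample divisors on normal projective surfaces are connected [11, III.7.9]. So the surface meets the intersection of two components. That intersection must have dimension $m-2$, which proves the claim.

We now show that $f(\Sigma)$ is horizontal. Let $\Sigma_i\subset\Gamma_i$ be the projections of $\Sigma$. If $\Sigma=\Sigma_1\times\Sigma_2$, then $f(\Sigma)$ is a product, and we are done.

Otherwise $\dim\Sigma_1+\dim\Sigma_2\ge m-1$, so each $\Sigma_i$ has codimension at most one. By normality, $\Gamma$ is smooth at a general point of $\Sigma$. There the local equation $f^*\rho$ is a product of two nonunits, and its differential vanishes. In particular $\partial_1\rho\circ df_1=0$. Since $df$ maps the general tangent space of $\Sigma$ onto that of $f(\Sigma)$, the latter variety is horizontal.

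But $\dim f(\Sigma)=m-2\ge N+\delta$, which contradicts Theorem 3.4. $\square$

*Remark.* When $X$ is the incidence variety of points and hyperplanes, the irreducibility statement is due to Benoist [6] and Poonen–Slavov [18]. They phrase it as a bound on the exceptional locus in Bertini's theorem. Their proofs use degeneration and counting over finite fields, respectively.

**4.3. Application.** We return to the notation of 1.6. For a subfield $E\subset K$ containing $\mathbb C$, let $\overline E\subset\overline K$ be the conjugate field.

**Lemma 4.4.** *Let $h$ be a formal CR mapping satisfying (1.8). If $E\subset K$ is a finitely generated extension of $\mathbb C(H)$, then $\rho'_h$ is a nonzero prime element of $E\otimes\overline E$.*

*Proof.* Choose a smooth projective variety $\Gamma$ with function field $E$ on which $H$ defines a morphism to $Y'$. Let $\Gamma\to\Gamma_0\to Y'$ be the Stein factorization. Then $\Gamma_0$ is normal, has dimension $m(h)$, and is finite over $Y'$. By Theorem 4.2, $\rho'$ defines a reduced irreducible divisor on $\Gamma_0\times\overline\Gamma_0$.

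Choose a smooth dense open set $U\subset\Gamma_0$ on which $H$ is regular and over which $\Gamma$ is smooth. Over $U\times\overline U$, the morphism $\Gamma\times\overline\Gamma\to\Gamma_0\times\overline\Gamma_0$ is smooth and proper, with connected fibres. The divisor of $\rho'_h$ in this part of $\Gamma\times\overline\Gamma$ is therefore reduced and irreducible, or empty.

Let $\Gamma'\subset\Gamma$ be a nonempty affine open set lying over $U$. The ring $E\otimes\overline E$ is a localization of the coordinate ring of $\Gamma'\times\overline{\Gamma'}$. So $\rho'_h$ is a nonzero prime or a unit in it. It is not a unit, since it lies in $\mathcal I$. $\square$

## §5. Formal versus algebraic

**5.1. The height of the ideal of relations.** This section concerns only the source.

**Theorem 5.2.** *Suppose that $M$ is not Levi-flat. For every finitely generated extension $E\subset K$ of $\mathbb C$, the prime ideal $\mathcal I\cap(E\otimes\overline E)$ has height at most one.*

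We may assume $\mathcal I\ne0$. Put $\mathcal J=\mathcal A\cap r^2\mathcal O$. Differentiating a nonzero element of $\mathcal I$ a suitable number of times in $z$, we obtain an element $G\in\mathcal I\setminus\mathcal J$, which we fix. It equals $r$ times a unit of $\mathcal O$, so $G_z$ and $G_\xi$ are nonzero in $\mathcal K$.

**5.3. Partial differentials.** Let $\Omega=\Omega_{\mathcal K/\mathbb C}$ be the space of Kähler differentials of the abstract field $\mathcal K$. The differentials of a transcendence basis form a basis of $\Omega$. In particular, $\mathcal K\otimes_E\Omega_{E/\mathbb C}$ is a subspace of $\Omega$ for every intermediate field $E$.

For $F=\sum a_j(t)b_j(\tau)\in\mathcal A$, set
$$d'F=\sum b_j\,da_j,\qquad d''F=\sum a_j\,db_j.$$
These are derivations from $\mathcal A$ to $\Omega$, and $d'F=-d''F$ for $F\in\mathcal I$. Let $\mathcal W$ be the $\mathcal K$-span of $d'\mathcal J$, or equivalently of $d''\mathcal J$.

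**Lemma 5.4.** *The space $\mathcal W$ is spanned by elements of $\Omega_{K/\mathbb C}$. It is also spanned by elements of $\Omega_{\overline K/\mathbb C}$.*

*Proof.* Let $D_k$ be the derivation $\partial/\partial\zeta_k$ of $\mathcal K$ in the coordinates $(t,\zeta)$. The common kernel of the $D_k$ is $K$, as one sees by embedding $\mathcal K$ in $K((\zeta_1))\cdots((\zeta_{n-1}))$. For $b\in\overline K$,
$$D_kb=b_{\zeta_k}-\frac{r_{\zeta_k}}{r_\xi}b_\xi=b_{\zeta_k}-\frac{G_{\zeta_k}}{G_\xi}b_\xi\quad\text{in }\mathcal K.$$

Let $D_k$ act on the first factor of $\mathcal K\otimes_K\Omega_{K/\mathbb C}$, a space which contains $\mathcal W$. If $F\in\mathcal J$, then $F_{\zeta_k}$ and $F_\xi$ lie in $\mathcal I$. The Leibniz rule therefore gives
$$G_\xi\,D_k(d'F)=G_\xi\,d'F_{\zeta_k}-G_{\zeta_k}\,d'F_\xi=d'\big(G_\xi F_{\zeta_k}-G_{\zeta_k}F_\xi\big).\tag{5.5}$$
Write $F=ar^2$ and $G=br$ in $\mathcal O$. Modulo $r^2$, both terms in the last parenthesis equal $2ab\,r\,r_\xi r_{\zeta_k}$. Their difference thus lies in $\mathcal J$, and $\mathcal W$ is stable under $D_k$.

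Fix a $K$-basis of $\Omega_{K/\mathbb C}$. The space $\mathcal W$ is spanned by its nonzero vectors of minimal support in this basis, each normalized to have a coefficient equal to $1$. Applying $D_k$ to such a vector gives a vector of $\mathcal W$ with smaller support, hence zero. So all its coefficients belong to $K$.

The second assertion is proved in the same way, using $d''$, $G_z$, and the derivations $\partial/\partial w_k$ in the coordinates $(w,\tau)$. $\square$

**5.6. The second Segre chain.** We now use the hypothesis that $M$ is not Levi-flat.

**Lemma 5.7.** *We have $\mathcal W=0$.*

*Proof.* Let $\mathcal K_2=\operatorname{Frac}\mathbb C[[w,w^*,\tau]]$. Embed $\mathcal K$ in $\mathcal K_2$ in two ways: by the inclusion $\iota_1$, and by the substitution $\iota_2$ of $w^*$ for $w$. These embeddings agree on $\overline K$. On $K$ they are given by the two halves of the map
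$$(w,w^*,\zeta,\xi)\mapsto(t,t^*)=\big(w,\ \xi+i\overline\Theta(w,\zeta,\xi),\ w^*,\ \xi+i\overline\Theta(w^*,\zeta,\xi)\big).$$

This map has generic rank $2n$. Indeed, along $w^*=0$ its last component is $\xi$, while $\overline\Theta_\zeta\ne0$. Substitution along a map of full generic rank is injective on formal series. So the fields $\iota_1K$ and $\iota_2K$ are algebraically independent over $\mathbb C$. Their differentials therefore span two subspaces of $\Omega_{\mathcal K_2/\mathbb C}$ with zero intersection.

By the first assertion of Lemma 5.4, the $\mathcal K_2$-spans of $\iota_1\mathcal W$ and $\iota_2\mathcal W$ lie in these two subspaces, respectively. By the second assertion, the two spans are equal. Hence they are zero. Since $\iota_1$ is injective on differentials, $\mathcal W=0$. $\square$

*Proof of Theorem 5.2.* For $F\in\mathcal I$ we have $G_zF-F_zG\in\mathcal J$. Lemma 5.7 gives $G_z\,d'F=F_z\,d'G$. So $d'\mathcal I$ spans a space of dimension at most one.

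Let $P=\mathcal I\cap(E\otimes\overline E)$. Its residue field is the compositum $\Lambda=E\overline E\subset\mathcal K$, and its height is
$$\operatorname{trdeg}_{\mathbb C}E-\operatorname{trdeg}_{\overline E}\Lambda.$$
By the conormal exact sequence
$$\Lambda\otimes P/P^2\xrightarrow{\ d'\ }\Lambda\otimes_E\Omega_{E/\mathbb C}\longrightarrow\Omega_{\Lambda/\overline E}\longrightarrow0,$$
this number is the dimension of the span of $d'P$. It is therefore at most one. $\square$

## §6. Linearity of the mapping

**6.1. Proof of Theorem 1.7.** Let $F\in\mathcal I$. Choose a finitely generated extension $E\subset K$ of $\mathbb C(H)$ with $F\in E\otimes\overline E$. In this domain, the prime $\mathcal I\cap(E\otimes\overline E)$ has height at most one, by Theorem 5.2. It contains the nonzero prime ideal $(\rho'_h)$, by Lemma 4.4. The two ideals are therefore equal, and $\rho'_h$ divides $F$. $\square$

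**6.2. Proof of Corollary 1.9.** (1) Both $\rho'_h$ and $\rho''_g$ generate $\mathcal I$, so their quotient is a unit of $\mathcal A$. It is then an invertible regular function on some product $\Gamma\times\overline\Gamma$ of irreducible affine varieties. By Rosenlicht's theorem [19], such a function is a product $a\otimes\bar b$ of functions on the two factors.

The involution $a\otimes\bar b\mapsto b\otimes\bar a$ fixes both generators, and hence their quotient. So $b$ is a real multiple of $a$, and the quotient has the form $\pm u\otimes\bar u$.

(2) Let $g$ be a formal CR mapping into the unit sphere. By Theorem 1.7,
$$1-\sum g_j\otimes\bar g_j=A\,\rho'_h,\qquad A\in\mathcal A.\tag{6.3}$$
Let $Z$ be the affine variety with coordinate ring $\mathbb C[H]$. Choose a finitely generated algebra $B\subset K$ that contains the coordinates of $H$ and $g$, and such that $A\in B\otimes\overline B$. Let $\pi:\Gamma\to Z$ be the corresponding dominant morphism. Then (6.3) is an identity on $\Gamma\times\overline\Gamma$.

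If $\pi(x)=\pi(x')\in M'$, this identity gives
$$\|g(x)\|^2=\|g(x')\|^2=\langle g(x),g(x')\rangle=1.$$
Thus $g$ is constant on every fibre of $\pi$ over $Z\cap M'$.

The set $Z\cap M'$ is Zariski dense in $Z$. To see this, let $q$ be a complex polynomial vanishing on it. By Tarski's transfer principle, $\operatorname{Re}q$ and $\operatorname{Im}q$ vanish at every solution of the real equations of $Z\cap M'$ in any real closed extension of $\mathbb R$. The real and imaginary parts of $H|_M$ form such a solution, because the fraction field of real formal series on $M$ can be ordered. So $q(H)$ vanishes on $M$. It follows that $q(H)=0$, which means that $q$ vanishes on $Z$.

The points of $Z$ over which $g$ takes more than one value form a constructible set. This set misses $Z\cap M'$, so it is not dense. Hence $g$ is constant on the general fibre of $\pi$. In characteristic zero, this implies $g_j\in\mathbb C(Z)=\mathbb C(H)$. $\square$

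**6.4. Proof of Theorem 1.2.** The smooth ample divisor $\mathcal M$ is connected, hence irreducible. Apply Theorem 3.2 with $\Sigma=\mathcal M$. One of the two jet maps is generically finite, and by conjugation so is the other.

The Jacobian of $\varphi_1$ is the complexified Levi determinant. Thus $M$ has Levi-nondegenerate points arbitrarily close to $p$. In particular, $(M,p)$ is holomorphically nondegenerate and not Levi-flat.

Lemma 2.4 gives $m(h)\ge n$, so $h$ satisfies (1.8). The identity map of $(M,p)$ also satisfies (1.8), because $n\le2n-2$. Write its lift as $v=(v_1,\dots,v_k)$ in a basis of $V$, and denote by $\rho_{ij}$ the matrix of $\rho$. Corollary 1.9 yields
$$\rho'_h=\pm\sum_{i,j\le k}\rho_{ij}\,e_i\otimes\bar e_j,\qquad e_i=uv_i.\tag{6.5}$$

What remains is the usual comparison of Hermitian decompositions (compare [7]). The $e_i$ are linearly independent over $\mathbb C$, because $Y$ spans $\mathbb P(V)$. Extend them to a linearly independent family $e_1,\dots,e_l\in K$ whose span contains the coordinates of $H$. Write $H=\sum e_if_i$ with $f_i\in V'$. Comparing coefficients in (6.5) gives
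$$\rho'(f_i,f_j)=\pm\rho_{ij}\quad\text{if } i,j\le k,\qquad\rho'(f_i,f_j)=0\quad\text{if } i>k.$$

Let $T$ send the given basis of $V$ to $f_1,\dots,f_k$, and put $\psi=\sum_{i>k}e_if_i$. Then $T^*\rho'=\pm\rho$, so $T$ is injective, and
$$H=u\,Tv+\psi.$$
The term $uTv$ is the orthogonal projection of $H$ onto the nondegenerate subspace $T(V)$. It is therefore a formal power series. Since $v(0)\ne0$, both $u$ and $\psi$ are formal power series. This proves (3).

For (2), note that $\rho$ is indefinite, since it is nondegenerate and has a null vector. The orthogonal complement of $T(V)$ is then positive definite, and $\psi=0$. So $h=[Tv]$, and its Zariski closure $T(Y)$ lies in $Y'$.

For (1), we have $m(h)=n=N$, so the Zariski closure of $h$ is $Y'$. As $Y'$ spans $\mathbb P(V')$, the vectors $f_1,\dots,f_l$ span $V'$. As $\rho'$ is nondegenerate, $f_i=0$ for $i>k$. Thus $T$ is an isomorphism, $h=[Tv]$ and $T(Y)=Y'$. Finally, $T^*\rho'=\pm\rho$ gives $T(M)=M'$. $\square$

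*Remark.* The nonsingularity of $M'$ was used only through (1.8). Theorem 1.2 therefore remains true for singular targets with $N+\delta\le2n-2$.

**6.6. Proof of Proposition 1.5.** A general linear projection gives a finite surjective morphism $F:Y'\to\mathbb P^{2n-1}$. The Hermitian forms of signature $(2n-1,1)$ are Zariski dense among all sesquilinear forms on $\mathbb C^{2n}$. By Bertini's theorem, one of them defines a sphere $S$ for which $M'=F^{-1}(S)$ is nonsingular.

Choose affine coordinates in which $S$ is the unit sphere. The Whitney map
$$W(t)=(t_1,\dots,t_{n-1},\,t_nt_1,\dots,t_nt_n)$$
satisfies
$$\|W(t)\|^2-1=(1+|t_n|^2)(\|t\|^2-1).$$
Fix $p\in S^{2n-1}$. After composing $W$ with an automorphism of $S$, we may assume that $W(p)$ is a regular value of $F$. Let $h=F^{-1}\circ W$, for a local branch of $F^{-1}$.

Then $\rho'_h$ equals the defining function of $S^{2n-1}$ multiplied by $1+t_n\tau_n$ and by a nonzero factor $a(t)\bar a(\tau)$. Conclusion (3) would make $1+t_n\tau_n$ the product of a series in $t$ and a series in $\tau$. This is impossible. $\square$
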